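\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\Adm}{\mathrm{Adm}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Wf}{W_{\mathrm f}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
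\newcommand{\cW}{\mathcal{W}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\one}{\mathbf{1}}

\title[Derived equivalences for singular blocks]{Derived equivalences for singular blocks of reductive groups and Rickard's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two linkage classes of representations of a connected reductive group in characteristic $p$ are derived equivalent whenever the corresponding stabilizers in the affine Weyl group are conjugate. The equivalences are given by bounded complexes of exact functors that are invertible up to homotopy. This proves a 1994 conjecture of Rickard, previously established for regular weights and, by Chuang and Rouquier, for general linear groups. The conjecture assumes that $p$ exceeds the Coxeter number; our result holds for every prime.
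\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $\Bbbk$ of characteristic $p>0$. Write $X$ for its weight lattice, $\Phi$ for its root system, $\Wf$ for its Weyl group, and $h$ for the largest Coxeter number of a component of $\Phi$. The affine Weyl group $W=\Wf\ltimes p\Z\Phi$ acts on $X$ by
\[
 w\cdot\lambda=w(\lambda+\rho)-\rho ,
\]
where $\rho$ is half the sum of the positive roots. The linkage principle decomposes the category of finite-dimensional rational $G$-modules as
\[
 \Rep(G)=\bigoplus_{\lambda\in X/W}\Rep_\lambda(G),
\]
where the composition factors of modules in $\Rep_\lambda(G)$ have highest weights in $W\cdot\lambda$. We call these summands \emph{blocks}, although they are not always indecomposable. The Grothendieck group of $\Rep_\lambda(G)$ is spanned by the Weyl characters $\chi(w\cdot\lambda)$.

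Jantzen's translation principle \cite[II.7.9]{Ja} shows that weights in the same facet have equivalent blocks. Rickard conjectured that at the derived level only the stabilizer of the weight matters \cite[Conjecture 4.1]{Ri}. We use the formulation recorded in \cite[\S7.5]{CR}. Suppose that the derived subgroup of $G$ is simply connected and that $p>h$. The conjecture asserts that, if $\lambda$ and $\mu$ have the same stabilizer in $W$, there are equivalences
\begin{equation}\label{eq:conj}
 K^b(\Rep_\lambda(G))\xrightarrow{\sim}K^b(\Rep_\mu(G)),\qquad
 D^b(\Rep_\lambda(G))\xrightarrow{\sim}D^b(\Rep_\mu(G))
\end{equation}
sending $\chi(w\cdot\lambda)$ to $\chi(w\cdot\mu)$ for all $w\in W$. In this article we prove this statement for all $G$ and all $p$.

\subsection{The equivalences of Rickard and Chuang--Rouquier}
Rickard proved his conjecture for trivial stabilizers \cite{Ri}. In that case the two blocks are already equivalent, and the issue is to lift the action of a simple reflection on characters. This is done by a two-term complex built from a wall-crossing functor. Such complexes were later developed by Rouquier into categorical braid group actions \cite{Ro}.

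For singular weights the conjecture compares blocks on different facets of the fundamental alcove. Chuang and Rouquier settled the case $G=GL_n$, for all $p$, as one of the applications of their theory of $\mathfrak{sl}_2$-categorifications \cite[\S7.5]{CR}. Their categorical action comes from tensoring with the natural representation and is particular to type $A$.

Several related results hold in all types. For $p>h$, the Hecke category acts on the principal block, by Bezrukavnikov--Riche \cite{BR} and Ciappara \cite{Ci}. Singular central characters of the enveloping algebra are described by the localization theorem of \cite{BMR}. Most important for us, Riche and Williamson \cite{RW} describe the tilting modules in any block, for any $p$, by parity sheaves on a partial affine flag variety.

\subsection{Equivalences in arbitrary type}
We construct the equivalences by descent from the full affine flag variety. This variety is available even when $p<h$, in which case $G$ has no regular block. The tilting modules in a block with stabilizer $W_I$ are comodules over a coalgebra $B_I$ in the Hecke category. If $W_Ix=xW_J$ and $x$ has minimal length in this coset, then the Rouquier complex of $x$ conjugates $B_I$ to $B_J$. It therefore descends to an invertible complex $\Theta_x$ between the two blocks.

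Descent requires the unit of a certain adjunction to split. For singular Soergel bimodules the analogous splitting uses the surjectivity of a Demazure operator, which can fail at torsion primes. We use instead a non-equivariant cohomology class of the affine flag variety, and this class exists in every characteristic.

\subsection{Applications to blocks of reductive groups}
Theorem~\ref{thm:rickard} gives the equivalences \eqref{eq:conj}. They are induced by a bounded complex of exact functors. In the range considered by Rickard, its terms are direct summands of sums of composites of translation functors.

It follows that the derived category of a block depends only on the conjugacy class of its stabilizer. For example, in type $E_8$ and large characteristic there are $473$ facets of the closed fundamental alcove that contain weights, but the blocks fall into at most $41$ derived equivalence classes (Corollary~\ref{cor:E8}). We do not determine whether blocks with non-conjugate stabilizers can be derived equivalent.

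\subsection{Specifics}
Section~\ref{sec:parity} recalls the theorem of Riche and Williamson, which is our main external input, and proves the splitting mentioned above. It also identifies pushforward with translation to an arbitrary facet, by the method that Ciappara used for walls \cite{Ci}.

Section~\ref{sec:hecke} treats Rouquier complexes. Their invertibility and their interpretation as resolutions of standard objects are well known \cite{Ro,LW,AR}; see \cite{Pa} for a one-sided singular version. We include short proofs that need no hypothesis on $p$.

Section~\ref{sec:descent} shows that our functors on tilting modules extend to exact functors on all modules. It also proves the descent lemma, which is a form of the comonadicity criterion for split units \cite{Me,Ba}. The complexes $\Theta_x$ are defined in Section~\ref{sec:braiding} and shown to be invertible in Theorem~\ref{thm:main}. The conjecture is deduced in Section~\ref{sec:applications}.

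\section{Parity sheaves and tilting modules}\label{sec:parity}

Until Section~\ref{sec:applications} we assume that $G$ is semisimple and simply connected.

\subsection{Alcoves}
Let
\[
 A=\{v\in X\otimes\mathbb R \mid 0<\langle v,\alpha^\vee\rangle<p \text{ for all positive roots }\alpha\},
\]
and let $S\subset W$ be the set of reflections in the walls of $A$. Then $(W,S)$ is a Coxeter system, with length function $\ell$. The letters $I,J,K$ always denote subsets of $S$ generating finite subgroups $W_I,W_J,W_K$. Let $A_I\subset\overline A$ be the facet with stabilizer $W_I$. A weight $\lambda$ has \emph{type $I$} if $\lambda+\rho\in A_I$. For a given $I$ there may be no such weight.

A coset $y\in W/W_I$ is \emph{dominant} if $y(A_I)$ lies in the open dominant cone. If $\lambda$ has type $I$, this says that $y\cdot\lambda$ is a dominant weight. Every element of a dominant coset is itself dominant, as an element of $W/W_\emptyset$.

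We write $L(\nu)$, $\nabla(\nu)$ and $T(\nu)$ for the simple, induced and indecomposable tilting modules of highest weight $\nu$. Let $\Tilt_\lambda$ be the category of tilting modules in $\Rep_\lambda=\Rep_\lambda(G)$. As for any highest weight category, the natural functor
\begin{equation}\label{eq:tilt}
 K^b(\Tilt_\lambda)\longrightarrow D^b(\Rep_\lambda)
\end{equation}
is an equivalence. See \cite[II.E]{Ja} for the basic theory of tilting modules.

\subsection{Whittaker sheaves}
We follow the conventions of \cite{RW}; see also \cite{Za}. Choose an algebraically closed field $\mathbb F$ of prime characteristic $p'$, where $p'$ does not divide $p\,|X/\Z\Phi|$. Choose a finite subfield $\Bbbk_0\subset\Bbbk$ containing a primitive $p'$-th root of unity. By a \emph{sheaf} we mean an object of a bounded derived category of constructible \'etale $\Bbbk_0$-sheaves, with support of finite type. The shift of sheaves is denoted by $[1]$, all sheaf operations are derived, and Tate twists are trivialized. The word \emph{complex} is reserved for chain complexes in an additive category.

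Let $H$ be the adjoint group over $\mathbb F$ that is Langlands dual to $G$, and let $\mathcal L$ be the neutral component of the loop group $H(\mathbb F(\!(z^p)\!))$. It has standard parahoric subgroups $P_I$, with $\Iw=P_\emptyset$ attached to the negative Borel subgroup. Put $\Fl_I=\mathcal L/P_I$ and $\Fl=\Fl_\emptyset$. The projection
\[
 \pi_I\colon\Fl\longrightarrow\Fl_I
\]
is smooth and proper. Its fibers are isomorphic to the flag variety $P_I/\Iw$, whose dimension we denote by $d_I$.

Let $\Iw_u^+$ be the pro-unipotent radical of the Iwahori subgroup attached to the positive Borel subgroup. Its orbits on $\Fl_I$ are affine spaces $O_y$ passing through the torus-fixed points $y\in W/W_I$. For $w\in y$, the map $O_w\to O_y$ is a trivial bundle of affine spaces.

A \emph{Whittaker sheaf} on $\Fl_I$ is a sheaf that is equivariant for $\Iw_u^+$ against the pullback of a fixed Artin--Schreier local system along a fixed generic additive character. These sheaves form a full triangulated subcategory of the category of all sheaves, and they are preserved by $\pi_I^*$ and $\pi_{I*}$. The orbit $O_y$ carries a nonzero Whittaker sheaf exactly when $y$ is dominant. In that case its Whittaker category is equivalent to the bounded derived category of finite-dimensional vector spaces, and is generated by a local system of rank one.

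A sheaf is \emph{$*$-even} if its cohomology sheaves vanish in odd degrees, \emph{$!$-even} if its Verdier dual is $*$-even, and \emph{even} if it is both. Induction on strata gives the usual parity vanishing \cite[\S2]{JMW}:
\begin{equation}\label{eq:parity}
 \Hom(E,E'[n])=0\quad\text{if $E$ is $*$-even, $E'$ is $!$-even and $n$ is odd.}
\end{equation}
This holds for Whittaker sheaves and also in the $\Iw$-equivariant derived category. We write $\sS_y(E)=H^\bullet(E_y)$ for the total stalk at $y$, and $\Hom^\bullet(E,E')=\bigoplus_n\Hom(E,E'[n])$.

\begin{lemma}\label{lem:stalks}
The functors $\pi_I^*$ and $\pi_{I*}$ preserve even Whittaker sheaves. On these sheaves the following hold.
\begin{enumerate}
\item $\sS_w\circ\pi_I^*\cong\sS_{wW_I}$ for all $w\in W$.
\item If $y\in W/W_I$ is dominant, then $\sS_y\circ\pi_{I*}$ has a finite filtration by subfunctors whose subquotients are even shifts of the $\sS_w$, one for each $w\in y$. If $y$ is not dominant, then $\sS_y=0$.
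\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) and the last assertion of (2) are clear. Let $y$ be dominant and let $E$ be a $*$-even Whittaker sheaf on $\Fl$. By proper base change, $\sS_y(\pi_{I*}E)=H^\bullet(\pi_I^{-1}(y),E)$. The fiber is paved by the affine spaces $Y_w=O_w\cap\pi_I^{-1}(y)$ for $w\in y$. The Whittaker local system on $O_w$ is pulled back from $O_y$, so $E$ is constant on $Y_w$. Hence $H_c^\bullet(Y_w,E)\cong\sS_w(E)[-2\dim Y_w]$, naturally in $E$. These groups lie in even degrees, so the long exact sequences of the paving break into short exact sequences. This proves (2).

In particular, both functors preserve $*$-even sheaves. The same argument applies to the inverse Artin--Schreier local system. Since $\pi_I$ is proper and $\pi_I^!=\pi_I^*[2d_I]$, Verdier duality shows that both functors preserve $!$-even sheaves.
\end{proof}

\begin{definition}
Let $\cP_I$ be the idempotent completion of the $\Bbbk$-linear category whose objects are the even Whittaker sheaves on $\Fl_I$ and whose morphism spaces are $\Bbbk\otimes_{\Bbbk_0}\Hom^\bullet(E,E')$.
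\end{definition}

The shift $[2]$ is isomorphic to the identity on $\cP_I$. Therefore the induced functors
\[
 \pi_I^*\colon\cP_I\to\cP_\emptyset,\qquad \pi_{I*}\colon\cP_\emptyset\to\cP_I
\]
are biadjoint. After extending scalars and forgetting gradings, $\sS_y$ becomes a functor from $\cP_I$ to finite-dimensional $\Bbbk$-vector spaces, and Lemma~\ref{lem:stalks} continues to hold.

\subsection{Splitting the unit}

\begin{lemma}\label{lem:split}
The unit $\eta\colon\Id_{\cP_I}\to\pi_{I*}\pi_I^*$ has a natural retraction.
\end{lemma}

\begin{proof}
Write $\pi=\pi_I$ and $d=d_I$. Exhaust $\Fl_I$ by closed finite unions of $\Iw$-orbits $Y_0\subset Y_1\subset\cdots$, where $Y_0$ is the base point. Each $Y_n$ is connected, since every orbit closure contains the base point. The complement of $\pi^{-1}Y_n$ in $\pi^{-1}Y_{n+1}$ is paved by affine spaces, so it has no compactly supported cohomology in odd degrees. Thus the restriction maps
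\[
 H^{2d}(\pi^{-1}Y_{n+1},\Bbbk_0)\longrightarrow H^{2d}(\pi^{-1}Y_n,\Bbbk_0)
\]
are surjective. We may therefore choose compatible classes $c_n\in H^{2d}(\pi^{-1}Y_n,\Bbbk_0)$ such that $c_0$ is the class of a point in $P_I/\Iw$.

On $Y_n$, compose cup product with $c_n$ and the trace map of $\pi$ to obtain
\[
 r_n\colon\pi_*\Bbbk_0\longrightarrow\pi_*\Bbbk_0[2d]\longrightarrow\Bbbk_0 .
\]
The trace commutes with base change, so $r_{n+1}$ restricts to $r_n$. The composite of $r_n$ with the unit $\Bbbk_0\to\pi_*\Bbbk_0$ is a scalar, because $Y_n$ is connected. Restriction to $Y_0$ shows that this scalar is $1$.

For a sheaf $E$ supported on $Y_n$, the projection formula identifies $\eta_E$ with the map $E\to E\otimes\pi_*\Bbbk_0$. Hence $\mathrm{id}_E\otimes r_n$ is a retraction of $\eta_E$. It is independent of $n$, natural in $E$ and compatible with shifts. Whittaker sheaves form a full subcategory of all sheaves, so this retraction passes to $\cP_I$.
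\end{proof}

\subsection{Tilting modules}\label{sec:RW}
The following statement combines Theorems 1.2, 1.4 and 1.6 of \cite{RW}, which are proved in Sections 7 and 8 of that paper.

\begin{theorem}[Riche--Williamson]\label{thm:RW}
Let $p$ be any prime and let $\lambda$ be a weight of type $I$. There is an equivalence of $\Bbbk$-linear categories $\Psi_\lambda\colon\Tilt_\lambda\to\cP_I$ with the following properties for each dominant $y\in W/W_I$.
\begin{enumerate}
\item $\Psi_\lambda T(y\cdot\lambda)$ is isomorphic to an even sheaf $E_y$ supported on $\overline{O_y}$ whose restriction to $O_y$ is a local system of rank one.
\item $\dim\sS_y(\Psi_\lambda N)=\dim\Hom_G(N,\nabla(y\cdot\lambda))$ for all $N\in\Tilt_\lambda$.
\end{enumerate}
\end{theorem}

The theorem is proved for the split form of $G$ over $\Bbbk_0$. It extends to $\Bbbk$ because tilting modules are defined over the prime field and their morphism spaces commute with extension of scalars. We need a functorial form of (2).

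\begin{lemma}\label{lem:nabla}
For dominant $y\in W/W_I$, there is an isomorphism
\[
 \Hom_G(N,\nabla(y\cdot\lambda))\cong\sS_y(\Psi_\lambda N)^*
\]
that is natural in $N\in\Tilt_\lambda$.
\end{lemma}

\begin{proof}
Put $\nu=y\cdot\lambda$. The kernel of $T(\nu)\to\nabla(\nu)$ has a good filtration with factors $\nabla(\nu')$ for weights $\nu'<\nu$. It is therefore a quotient of a direct sum $N'$ of modules $T(\nu')$ with $\nu'<\nu$, by a submodule with a good filtration. This gives an exact sequence of functors on $\Tilt_\lambda$,
\begin{equation}\label{eq:presentation}
 \Hom_G(-,N')\to\Hom_G(-,T(\nu))\to\Hom_G(-,\nabla(\nu))\to0 .
\end{equation}

Let $j$ and $i$ be the inclusions of $O_y$ and $\overline{O_y}\setminus O_y$ in $\Fl_I$. The first term of the triangle $i_*i^!E_y\to E_y\to j_*j^*E_y$ is $!$-even. By \eqref{eq:parity}, for every even $E$ the map
\[
 \Hom^\bullet(E,E_y)\longrightarrow\Hom^\bullet(j^*E,j^*E_y)\cong\sS_y(E)^*
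\]
is surjective. We obtain a natural surjection $\Hom_G(N,T(\nu))\to\sS_y(\Psi_\lambda N)^*$. It kills the maps that factor through $N'$, since $\sS_y(\Psi_\lambda N')=0$ by Theorem~\ref{thm:RW}(2). By \eqref{eq:presentation} it induces a natural surjection from $\Hom_G(N,\nabla(\nu))$. This is an isomorphism because the dimensions agree.
\end{proof}

\subsection{Translation functors}\label{sec:translation}
This subsection is used only to describe the terms of our complexes when $p\geq h$. We first recall how $\Psi_\lambda$ is constructed, working over $\Bbbk_0$.

Let $\Gr$ be the affine Grassmannian of $H$ in the variable $z$, and let $\Sat$ be the geometric Satake equivalence \cite{MV}. By \cite{BGMRR} there is an equivalence $\cW$ from $\Rep(G)$ to Iwahori--Whittaker perverse sheaves on $\Gr$, with a natural isomorphism $\cW(N\otimes V)\cong\cW(N)\star\Sat(V)$. These perverse sheaves are canonically equivariant for the loop rotation group $\mathbb G_m$.

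The component of the fixed locus $\Gr^{\boldsymbol\mu_p}$ through $z^{\lambda+\rho}$ is identified with $\Fl_I$ by $gP_I\mapsto gz^{\lambda+\rho}$ \cite[Proposition 4.7]{RW}. The \emph{Smith category} of the fixed locus is its $\mathbb G_m$-equivariant derived category modulo the sheaves whose stalks are perfect over $\Bbbk_0[\boldsymbol\mu_p]$. \emph{Smith restriction} is restriction to the fixed locus followed by this quotient. It commutes with $*$-pullback, tensor product and proper pushforward; see \cite{Tr} and \cite[\S5]{Ci}.

For $N\in\Tilt_\lambda$, the Smith restriction of $\cW(N)$ vanishes on all other components. Up to a fixed shift, its part on $\Fl_I$ is $\Psi_\lambda N$. Here even sheaves are regarded as objects of the Smith category by lifting them to $\mathbb G_m/\boldsymbol\mu_p$-equivariant sheaves. The graded morphisms between two such lifts surject, with the same kernel, onto $\Hom^\bullet$ and onto the morphisms in the Smith category. This identification of morphisms is compatible with $\pi_{I*}$, since both surjections are.

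If $p\geq h$, the weight $0$ has type $\emptyset$. The next result is due to Ciappara \cite{Ci} when $|I|=1$ and $p>h$, and we follow his method.

\begin{proposition}\label{prop:translation}
Suppose that $p\geq h$ and that $\lambda$ has type $I$. Under $\Psi_0$ and $\Psi_\lambda$, the translation functors $T_0^\lambda$ and $T_\lambda^0$ correspond to $\pi_{I*}$ and $\pi_I^*$, respectively.
\end{proposition}

\begin{proof}
By adjunction it suffices to treat $T_0^\lambda$. This is the functor $-\otimes L(\nu)$ followed by projection to $\Rep_\lambda$, where $\nu$ is the dominant element of $\Wf\lambda$. Let $Z\subset\Gr\times\Gr$ consist of the pairs in relative position at most $\nu$, with projections $a$ and $b$. Then
\[
 \cW(N\otimes L(\nu))\cong b_*(a^*\cW(N)\otimes\mathcal K),
\]
where $\mathcal K$ is the sheaf on $Z$ induced by $\Sat(L(\nu))$. On the locus of relative position $\nu$, the sheaf $\mathcal K$ is a shifted constant sheaf of rank one.

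Let $N\in\Tilt_0$, and take the Smith restriction of this formula to the component $\Fl_I$ through $z^{\lambda+\rho}$. The Smith restriction of $\cW(N)$ is supported on the component $\Fl$ through $z^\rho$. So the right side is computed by the correspondence $Z\cap(\Fl\times\Fl_I)$.

This correspondence is a union of $\mathcal L$-orbits. Each orbit contains a point $(z^\rho,z^{w(\lambda+\rho)})$ with $w\in W$, and its relative position is the dominant conjugate of $w(\lambda+\rho)-\rho$. Fix a $\Wf$-invariant Euclidean norm. A point outside $\overline A$ is brought strictly closer to $\rho\in A$ by reflection in a suitable wall of $A$. Hence $\lambda+\rho$ is the unique point of its $W$-orbit nearest to $\rho$, at distance $|\nu|$. On the other hand, dominant weights below $\nu$ have norm at most $|\nu|$. Thus only $w\in W_I$ occurs.

The correspondence is therefore the graph of $\pi_I$, and it lies in the locus of relative position $\nu$. We obtain $\Psi_\lambda T_0^\lambda\cong\pi_{I*}\Psi_0[n]$ in the Smith category, for some $n$. Both $\Psi_\lambda T_0^\lambda$ and $\pi_{I*}\Psi_0$ are nonzero and take even values, so $n$ is even and the shift can be omitted.
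\end{proof}

\section{The Hecke category and Rouquier complexes}\label{sec:hecke}

\subsection{The coalgebras $B_I$}
Let $\cD$ be the $\Iw$-equivariant derived category of $\Fl$. It is monoidal under convolution $\star$, with unit $\one$, and it acts on the right on Whittaker sheaves on $\Fl$. Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the constant sheaf on the cell $\Iw\,w\,\Iw/\Iw$, with no shift. We use the standard isomorphisms
\begin{equation}\label{eq:standard}
 \Delta_w\star\Delta_s\cong\Delta_{ws}\ \text{ if }\ell(ws)>\ell(w),\qquad
 \Delta_s\star\nabla_s[2]\cong\one\cong\nabla_s[2]\star\Delta_s ,
\end{equation}
where $s\in S$.

Let $B_I\in\cD$ be the constant sheaf on $P_I/\Iw$, and write $B_s=B_{\{s\}}$. The object $B_I$ is a coalgebra. Its counit is restriction to the base point, and its comultiplication is pullback along the multiplication map $P_I\times^{\Iw}P_I/\Iw\to P_I/\Iw$. Base change gives an isomorphism of comonads
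\begin{equation}\label{eq:comonad}
 -\star B_I\cong\pi_I^*\pi_{I*},
\end{equation}
both on $\cD$ and on Whittaker sheaves. By adjunction,
\begin{equation}\label{eq:lines}
 \Hom(B_I,\one)=\Bbbk_0,\qquad
 \Hom(B_I,B_I\star B_I)=H^0_{\Iw}(P_I\times^{\Iw}P_I/\Iw)=\Bbbk_0 .
\end{equation}

Let $\cH$ be the smallest full subcategory of $\cD$ that contains all the $B_I$ and is closed under convolution, finite direct sums and even shifts. Its objects are even, by \eqref{eq:comonad} and the argument of Lemma~\ref{lem:stalks}. The functor $-\star B_I$ has right adjoint $\pi_I^!\pi_{I*}\cong-\star B_I[2]$. Applying the anti-automorphism $g\mapsto g^{-1}$ gives the same statement for left convolution. Hence, for every $B\in\cH$, the functors $-\star B$ and $B\star-$ on $\cD$ have right adjoints that preserve $\cH$.

\subsection{Resolutions}
Let $\Mod(\cH)$ be the abelian category of linear functors from $\cH$ to $\Bbbk_0$-vector spaces. For $E\in\cD$, put $\sh(E)=\Hom(E,-)\in\Mod(\cH)$. We apply $\sh$ to complexes term by term. By Yoneda's lemma, $\sh$ embeds $\cH$ contravariantly in the projective objects of $\Mod(\cH)$. It therefore induces a fully faithful contravariant functor $K^b(\cH)\to D^b(\Mod(\cH))$.

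We say that $C\in K^b(\cH)$ \emph{resolves} $E\in\cD$ if $\sh(C)\cong\sh(E)$ in $D^b(\Mod(\cH))$. By full faithfulness, two complexes that resolve the same sheaf are homotopy equivalent.

\begin{lemma}\label{lem:resolve}
Suppose that $C$ resolves $E$, and let $D$ be a bounded complex in $\cH$. Then
\[
 \sh(C\star D)\cong\sh(E\star D),\qquad \sh(D\star C)\cong\sh(D\star E)
\]
in $D^b(\Mod(\cH))$, where $E\star D$ and $D\star E$ are formed term by term.
\end{lemma}

\begin{proof}
The right adjoints of the functors $-\star D^i$ form a bounded complex of endofunctors of $\cH$. Precomposition with it is a bounded complex of exact endofunctors of $\Mod(\cH)$, so it acts on the derived category. It takes $\sh(C)$ to $\sh(C\star D)$ and $\sh(E)$ to $\sh(E\star D)$. The second isomorphism is proved in the same way.
\end{proof}

For $s\in S$, the open cell and the base point of $P_{\{s\}}/\Iw\cong\mathbb P^1$ give distinguished triangles
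\begin{equation}\label{eq:triangles}
 \Delta_s\to B_s\to\one\to\Delta_s[1],\qquad \one\to B_s[2]\to\nabla_s[2]\to\one[1].
\end{equation}
Define $F_s=(B_s\to\one)$ in degrees $0,1$ and $F_s'=(\one\to B_s[2])$ in degrees $-1,0$. For $x\in W$, choose a reduced expression $x=s_1\cdots s_m$. The \emph{Rouquier complex} of $x$ is $F_x=F_{s_1}\star\cdots\star F_{s_m}$.

\begin{proposition}\label{prop:rouquier}
The complex $F_x$ resolves $\Delta_x$ and is invertible in the monoidal category $K^b(\cH)$.
\end{proposition}

\begin{proof}
By \eqref{eq:parity}, the functor $\sh$ takes a distinguished triangle $E'\to E\to E''$ with $E'$ and $E''$ both $*$-even to a short exact sequence.

We prove the first assertion by induction on length, the case $x=1$ being trivial. Suppose that $F_w$ resolves $\Delta_w$ and that $\ell(ws)>\ell(w)$. By Lemma~\ref{lem:resolve}, $\sh(F_w\star F_s)$ is isomorphic to the complex
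\[
 \sh(\Delta_w)\longrightarrow\sh(\Delta_w\star B_s)
\]
in degrees $-1,0$. From \eqref{eq:standard} and \eqref{eq:triangles} we get a triangle $\Delta_{ws}\to\Delta_w\star B_s\to\Delta_w$. So the displayed map is injective with cokernel $\sh(\Delta_{ws})$, as required.

In particular $F_s$ resolves $\Delta_s$. Hence $\sh(F_s\star F_s')$ is isomorphic to the complex
\[
 \sh(\Delta_s\star B_s[2])\longrightarrow\sh(\Delta_s)
\]
in degrees $0,1$. The triangle $\Delta_s\to\Delta_s\star B_s[2]\to\one$ shows that this map is surjective with kernel $\sh(\one)$. Thus $F_s\star F_s'$ resolves $\one$, and so is homotopy equivalent to $\one$. The same argument on the other side gives $F_s'\star F_s\simeq\one$.
\end{proof}

\subsection{Conjugate parabolic subgroups}

\begin{proposition}\label{prop:conjugate}
Suppose that $W_Ix=xW_J$ and that $x$ has minimal length in this coset. Then there is an isomorphism of coalgebras in $K^b(\cH)$,
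\[
 F_x^{-1}\star B_I\star F_x\cong B_J .
\]
\end{proposition}

\begin{proof}
Let $Y\subset\Fl$ be the union of the cells indexed by $W_Ix=xW_J$. It is locally closed, being the preimage of a cell of $\Fl_J$. We have $\ell(ux)=\ell(u)+\ell(x)$ for $u\in W_I$ and $\ell(xv)=\ell(x)+\ell(v)$ for $v\in W_J$. Therefore both multiplication maps
\[
 P_I\times^{\Iw}(\Iw\,x\,\Iw/\Iw)\longrightarrow Y\longleftarrow(\Iw\,x\,\Iw)\times^{\Iw}(P_J/\Iw)
\]
are isomorphisms. It follows that $B_I\star\Delta_x$ and $\Delta_x\star B_J$ are both the extension by zero of the constant sheaf on $Y$. By Lemma~\ref{lem:resolve} and Proposition~\ref{prop:rouquier}, the complexes $B_I\star F_x$ and $F_x\star B_J$ both resolve this sheaf. This gives an isomorphism of objects $\varphi\colon F_x^{-1}\star B_I\star F_x\to B_J$.

Transport the coalgebra structure of the source along $\varphi$. By \eqref{eq:lines}, the resulting counit and comultiplication are $a$ and $b$ times those of $B_J$, for scalars $a$ and $b$. The counit axiom gives $ab=1$. Hence $a\varphi$ is an isomorphism of coalgebras.
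\end{proof}

\section{The 2-category of admissible functors and descent}\label{sec:descent}

\subsection{Definition of the 2-category}

\begin{definition}
A functor $\cP_I\to\cP_J$ is \emph{admissible} if it is a direct summand of a finite direct sum of composites of functors $\pi_K^*$ and $\pi_{K*}$. Let $\Adm(I,J)$ be the category of admissible functors and all natural transformations. Let $\fK$ be the 2-category with objects the subsets $I$ and morphism categories
\[
 \fK(I,J)=K^b(\Adm(I,J)),
\]
where composition is given by total complexes.
\end{definition}

An isomorphism in $\fK(I,J)$ is thus a homotopy equivalence of complexes of functors. The category $\Adm(I,J)$ is idempotent complete because $\cP_J$ is. The bounded homotopy category of an idempotent complete additive category is again idempotent complete \cite[Theorem 2.8]{BS}, so $\fK(I,J)$ is idempotent complete.

By \eqref{eq:comonad}, right convolution defines a functor $K^b(\cH)\to\fK(\emptyset,\emptyset)$ that reverses the monoidal product. We write $\sF_x$ for the image of $F_x$.

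\subsection{Extension to all modules}
When $\lambda$ has type $I$, we use $\Psi_\lambda$ and \eqref{eq:tilt} to identify $K^b(\cP_I)$ with $D^b(\Rep_\lambda)$. An admissible functor acts on these homotopy categories term by term.

\begin{proposition}\label{prop:exact}
Let $\lambda$ and $\mu$ have types $I$ and $J$. Every admissible functor $\cP_I\to\cP_J$ induces a $t$-exact functor $D^b(\Rep_\lambda)\to D^b(\Rep_\mu)$.
\end{proposition}

\begin{proof}
For any $K$, call $C\in K^b(\cP_K)$ \emph{connective} if each complex of vector spaces $\sS_y(C)$ has no cohomology in positive degrees. By Lemma~\ref{lem:stalks}, the functors $\pi_K^*$ and $\pi_{K*}$ preserve connective complexes.

An object $C\in D^b(\Rep_\lambda)$ lies in $D^{\leq0}$ if and only if $\Hom(C,\nabla(\nu)[-n])=0$ for all dominant $\nu\in W\cdot\lambda$ and all $n>0$. Indeed, the top cohomology module of a nonzero $C$ has a simple quotient, which embeds in some $\nabla(\nu)$. Tilting modules have no higher extensions to induced modules. So for a complex $C$ of tilting modules and dominant $y$, Lemma~\ref{lem:nabla} gives
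\[
 \Hom_{D^b(\Rep_\lambda)}(C,\nabla(y\cdot\lambda)[-n])\cong H^n(\sS_y(C))^* .
\]
Thus $D^{\leq0}$ consists exactly of the connective complexes. The same holds for $\mu$.

It follows that a composite of functors $\pi_K^*$ and $\pi_{K*}$ from $\cP_I$ to $\cP_J$ is right $t$-exact. Its left adjoint is another such composite, so it is also left $t$-exact. Direct sums and summands of $t$-exact functors are $t$-exact.
\end{proof}

Restricting to hearts, we see that an admissible functor extends to an exact functor $\Rep_\lambda\to\Rep_\mu$. Natural transformations extend as well, linearly and compatibly with both kinds of composition. Hence complexes of admissible functors extend, and so do homotopy equivalences between them. An exact functor that preserves tilting modules is recovered in this way from its restriction to them.

\subsection{Descent}

\begin{lemma}\label{lem:descent}
Let $U\colon\mathcal A\to\mathcal C$ be a functor with right adjoint $R$, unit $\eta$ and counit $\varepsilon$. Suppose that $\mathcal A$ is idempotent complete and that $\eta$ has a natural retraction $r$. Then $N\mapsto(UN,U\eta_N)$ is an equivalence from $\mathcal A$ to the category of comodules over the comonad $UR$. The object corresponding to a comodule $M$ is a retract of $RM$.
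\end{lemma}

\begin{proof}
For $f\colon N\to N'$ we have $f=r_{N'}\circ RUf\circ\eta_N$, so $U$ is faithful. A comodule map $g\colon UN\to UN'$ satisfies $U\eta_{N'}\circ g=URg\circ U\eta_N$. Composing with $Ur_{N'}$ gives $g=U(r_{N'}\circ Rg\circ\eta_N)$. This proves full faithfulness.

Let $\delta\colon M\to URM$ be a comodule, so that $\varepsilon_M\circ\delta=\mathrm{id}$ and $UR\delta\circ\delta=U\eta_{RM}\circ\delta$. Put $e=r_{RM}\circ R\delta$, an endomorphism of $RM$. Coassociativity gives $Ue\circ\delta=\delta$. Together with the naturality of $r$, it also gives
\[
 R\delta\circ e=r_{RURM}\circ RUR\delta\circ R\delta=r_{RURM}\circ RU\eta_{RM}\circ R\delta=\eta_{RM}\circ e .
\]
Composing with $r_{RM}$ shows that $e^2=e$. Now set $q=\varepsilon_M\circ Ue$. Then $q\circ\delta=\mathrm{id}$ and
\[
 \delta\circ q=\varepsilon_{URM}\circ U(R\delta\circ e)=\varepsilon_{URM}\circ U\eta_{RM}\circ Ue=Ue .
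\]
So the comodule map $\delta$ identifies $M$ with the image of the idempotent $Ue$. If $N$ is the image of $e$, then $M\cong UN$ as comodules.
\end{proof}

We will apply the lemma to composition with a $1$-morphism of $\fK$. Suppose that $U\in\fK(J,\emptyset)$ has a right adjoint $R$ in $\fK$ and that the unit has a retraction. Then, for every $K$, composition with $U$ identifies $\fK(K,J)$ with the category of $UR$-comodules in $\fK(K,\emptyset)$.

\section{Braiding complexes}\label{sec:braiding}

In this section we fix $I$, $J$ and $x\in W$ such that $W_Ix=xW_J$, with $x$ of minimal length in this coset.

\subsection{Definition of the equivalences}
Consider the $1$-morphisms
\[
 U=\pi_J^*\in\fK(J,\emptyset),\qquad U'=\sF_x\circ\pi_I^*\in\fK(I,\emptyset).
\]
By Proposition~\ref{prop:rouquier}, $\sF_x$ is part of an adjoint equivalence in $\fK$. So $U$ and $U'$ have right adjoints $R=\pi_{J*}$ and $R'=\pi_{I*}\circ\sF_x^{-1}$. Both units have retractions by Lemma~\ref{lem:split}.

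By \eqref{eq:comonad}, the comonads $UR$ and $U'R'$ are given by right convolution with $B_J$ and with $F_x^{-1}\star B_I\star F_x$. We identify them using Proposition~\ref{prop:conjugate}. Then $U$ and $U'$ are comodules over the same comonad, and Lemma~\ref{lem:descent} applies to both.

\begin{definition}\label{def:theta}
Let $\Theta_x\in\fK(I,J)$ and $\Theta_x'\in\fK(J,I)$ be the $1$-morphisms determined up to isomorphism by the isomorphisms of comodules
\begin{equation}\label{eq:theta}
 U\circ\Theta_x\cong U',\qquad U'\circ\Theta_x'\cong U .
\end{equation}
\end{definition}

\begin{remark}\label{rem:terms}
By Lemma~\ref{lem:descent}, $\Theta_x$ is a direct summand of $\pi_{J*}\circ\sF_x\circ\pi_I^*$ in $\fK(I,J)$. Apply \cite[Theorem 2.8]{BS} to the idempotent complete additive category generated by the terms of this complex. We find that $\Theta_x$ can be chosen so that its terms are direct summands of finite sums of functors
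\[
 E\longmapsto\pi_{J*}(\pi_I^*E\star B_{s_1}\star\cdots\star B_{s_m}),\qquad s_1,\dots,s_m\in S .
\]
\end{remark}

\subsection{Characters}
Let $\mathsf M=\mathrm{sgn}\otimes_{\Z\Wf}\Z W$. This right $W$-module is a free abelian group on the elements $1\otimes w$ with $w$ dominant. Put $\sigma_K=\sum_{u\in W_K}u$. For $E\in\cP_\emptyset$ define
\[
 \ch(E)=\sum_{w\text{ dominant}}\dim\sS_w(E)\,(1\otimes w)\in\mathsf M ,
\]
and extend $\ch$ to $K^b(\cP_\emptyset)$ by taking Euler characteristics.

\begin{lemma}\label{lem:char}
For $E\in\cP_\emptyset$ we have $\ch(\pi_K^*\pi_{K*}E)=\ch(E)\sigma_K$ and $\ch(\sF_xE)=\ch(E)x$.
\end{lemma}

\begin{proof}
We compare the contributions of a coset $y\in W/W_K$ to the two sides of the first formula. If $y$ is dominant, they agree by Lemma~\ref{lem:stalks}. If not, $y$ contributes zero on the left. Suppose that such a $y$ contains a dominant element $w$. Then $w(A_K)$ lies on a wall of the dominant cone, so $swW_K=wW_K$ for a reflection $s\in\Wf$. Hence $(1\otimes w)\sigma_K=-(1\otimes w)\sigma_K$, and $y$ contributes zero on the right as well.

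Taking $K=\{s\}$ gives $\ch(\sF_sE)=\ch(E)(1+s)-\ch(E)=\ch(E)s$. This extends to complexes, and the second formula follows.
\end{proof}

For a weight $\lambda$ of type $I$, define $\iota_\lambda\colon K_0(\Rep_\lambda)\to\mathsf M$ on the basis of Weyl characters by
\begin{equation}\label{eq:iota}
 \iota_\lambda\,\chi(w\cdot\lambda)=(1\otimes w)\sigma_I ,
\end{equation}
where $w\cdot\lambda$ is dominant. This map is injective, because distinct dominant cosets involve disjoint sets of basis elements of $\mathsf M$. Formula \eqref{eq:iota} then holds for all $w\in W$. Indeed, both sides change sign when $w$ is multiplied on the left by a reflection in $\Wf$, and both vanish when $w(\lambda+\rho)$ is fixed by such a reflection. By Theorem~\ref{thm:RW}(2) and Lemma~\ref{lem:stalks}(1),
\begin{equation}\label{eq:iotach}
 \iota_\lambda[N]=\ch(\pi_I^*\Psi_\lambda N)\qquad\text{for }N\in\Tilt_\lambda .
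\end{equation}

\subsection{Invertibility}

\begin{theorem}\label{thm:main}
The $1$-morphisms $\Theta_x$ and $\Theta_x'$ are mutually inverse in $\fK$. If $\lambda$ and $\mu$ are weights of types $I$ and $J$, they extend to bounded complexes of exact functors
\[
 \Theta_x\colon\Rep_\lambda\to\Rep_\mu,\qquad\Theta_x'\colon\Rep_\mu\to\Rep_\lambda
\]
whose composites are homotopy equivalent to the identity functors. On Grothendieck groups, $\Theta_x$ sends $\chi(w\cdot\lambda)$ to $\chi(wx\cdot\mu)$ for all $w\in W$.
\end{theorem}

\begin{proof}
Precomposition with a $1$-morphism preserves isomorphisms of comodules. So \eqref{eq:theta} gives isomorphisms of comodules
\[
 U'\circ\Theta_x'\circ\Theta_x\cong U\circ\Theta_x\cong U',\qquad
 U\circ\Theta_x\circ\Theta_x'\cong U'\circ\Theta_x'\cong U .
\]
By the full faithfulness in Lemma~\ref{lem:descent}, we get $\Theta_x'\circ\Theta_x\cong\Id$ and $\Theta_x\circ\Theta_x'\cong\Id$ in $\fK$. The second assertion now follows from Proposition~\ref{prop:exact} and the discussion after it.

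Let $N\in\Tilt_\lambda$. By \eqref{eq:theta}, \eqref{eq:iotach} and Lemma~\ref{lem:char},
\[
 \iota_\mu[\Theta_xN]=\ch(\pi_J^*\Theta_x\Psi_\lambda N)=\ch(\sF_x\pi_I^*\Psi_\lambda N)=(\iota_\lambda[N])\,x .
\]
Tilting modules span $K_0(\Rep_\lambda)$, so this formula holds for every class. Since $\sigma_Ix=x\sigma_J$, we obtain
\[
 \iota_\mu\,\Theta_x\chi(w\cdot\lambda)=(1\otimes w)\sigma_Ix=(1\otimes wx)\sigma_J=\iota_\mu\,\chi(wx\cdot\mu).
\]
The last assertion follows from the injectivity of $\iota_\mu$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Rickard's conjecture}
We return to an arbitrary connected reductive group $G$ over $\Bbbk$, with no condition on the prime $p$.

\begin{theorem}\label{thm:rickard}
Let $\lambda,\mu\in X$ have the same stabilizer for the dot action of $W$. Then there is a bounded complex $\Theta$ of exact functors $\Rep_\lambda(G)\to\Rep_\mu(G)$ that is invertible up to homotopy. It induces equivalences
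\[
 K^b(\Rep_\lambda(G))\xrightarrow{\sim}K^b(\Rep_\mu(G)),\qquad
 D^b(\Rep_\lambda(G))\xrightarrow{\sim}D^b(\Rep_\mu(G))
\]
sending $\chi(w\cdot\lambda)$ to $\chi(w\cdot\mu)$ for all $w\in W$.

If $p\geq h$ and the derived subgroup of $G$ is simply connected, then the terms of $\Theta$ can be taken to be direct summands of finite sums of composites of translation functors.
\end{theorem}

\begin{proof}
Let $G'$ be the simply connected cover of the derived subgroup of $G$, and let $Z$ be the maximal central torus of $G$. The map $G'\times Z\to G$ is a central isogeny, and a $(G'\times Z)$-module descends to $G$ exactly when its weights lie in $X$. The weights of a module in the block of $\lambda$ lie in $\lambda+\Z\Phi$, so $Z$ acts on it by a fixed character. Hence restriction identifies $\Rep_\lambda(G)$ with the corresponding block of $G'$. This identification preserves stabilizers, Weyl characters and translation functors. If the derived subgroup is simply connected, every weight of $G'$ is the restriction of a weight of $G$. We may therefore assume that $G$ is semisimple and simply connected.

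The statement is unchanged if we move $\lambda$ and $\mu$ by the same element of $W$. So we may assume that $\lambda$ has type $I$ for some $I$. Write $\mu=x\cdot\mu_0$, where $\mu_0$ has type $J$ and $x$ has minimal length in $xW_J$. Equality of the stabilizers says that $W_I=xW_Jx^{-1}$. Apply Theorem~\ref{thm:main} to $\lambda$ and $\mu_0$, and put $\Theta=\Theta_x$. We have $\Rep_{\mu_0}=\Rep_\mu$ and $\chi(wx\cdot\mu_0)=\chi(w\cdot\mu)$.

A bounded complex of exact functors acts on bounded homotopy and derived categories by forming total complexes. Homotopy equivalent complexes act by isomorphic functors. Thus $\Theta$ induces the two equivalences.

Finally, let $p\geq h$. For each $s\in S$ there is a weight $\lambda_s$ of type $\{s\}$ \cite[II.6.3]{Ja}. Put $\theta_s=T_{\lambda_s}^0T_0^{\lambda_s}$. By Remark~\ref{rem:terms} and Proposition~\ref{prop:translation}, the terms of $\Theta$ are direct summands of finite sums of functors $T_0^{\mu_0}\theta_{s_m}\cdots\theta_{s_1}T_\lambda^0$.
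\end{proof}

\begin{remark}
The hypothesis on stabilizers is necessary for an equivalence with this effect on characters. Suppose that $u\cdot\lambda=\lambda$, and choose a translation $w\in W$ such that $w\cdot\mu$ and $wu\cdot\mu$ are both dominant. Since $\chi(wu\cdot\lambda)=\chi(w\cdot\lambda)$, we must have $\chi(wu\cdot\mu)=\chi(w\cdot\mu)$, which forces $u\cdot\mu=\mu$. The inverse equivalence gives the opposite inclusion.
\end{remark}

\subsection{Derived equivalence classes of blocks}

\begin{corollary}\label{cor:conjugate}
If the stabilizers of $\lambda$ and $\mu$ are conjugate in $W$, then $\Rep_\lambda(G)$ and $\Rep_\mu(G)$ have equivalent bounded homotopy categories and equivalent bounded derived categories. In particular, if $\Phi$ is irreducible and simply laced of rank at least two, then all blocks whose stabilizers have order two are derived equivalent.
\end{corollary}

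\begin{proof}
Replace $\mu$ by a suitable element of $W\cdot\mu$ and apply Theorem~\ref{thm:rickard}. In the second case the Coxeter graph of $(W,S)$ is connected and all its edges have label $3$. Hence all reflections of $W$ are conjugate.
\end{proof}

\begin{corollary}\label{cor:E8}
If $G$ is simple of type $E_8$ and $p\geq7$, then the categories $\Rep_\lambda(G)$ fall into at most $41$ derived equivalence classes.
\end{corollary}

\begin{proof}
Let $a_0,\dots,a_8$ be the affine functions defining the walls of $A$. Thus $a_i(v)=\langle v,\alpha_i^\vee\rangle$ for $i\geq1$, and $\sum_i n_ia_i=p$, where the marks $n_i$ are $1,2,3,4,5,6,4,2,3$. Identify $S$ with $\{0,\dots,8\}$, and let $\lambda$ have type $I$. Evaluating at $\lambda+\rho$ shows that the greatest common divisor of the $n_i$ with $i\notin I$ divides $p$. It is therefore $1$.

Choose integers $b_i$, with $b_i=0$ for $i\in I$, such that $\sum_i n_ib_i=1$. The point with coordinates $a_i=pb_i$ is fixed by $W_I$. It lies in $pX=p\Z\Phi$, which is the $W$-orbit of the origin. So $W_I$ is conjugate to a subgroup of $\Wf$. This subgroup is the stabilizer of a point, hence is parabolic. The Weyl group of type $E_8$ has $41$ conjugacy classes of parabolic subgroups \cite[Appendix A]{GP}, and Corollary~\ref{cor:conjugate} applies.
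\end{proof}

For comparison, when $p$ is large there is a weight of type $I$ exactly when the marks outside $I$ have no common factor. This holds for $511-(31+7+1-1)=473$ subsets $I$, which is the number quoted in the introduction.

\end{document}
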